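# Comparison principle for fully nonlinear subelliptic equations with Hölder coefficients and applications

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the comparison principle for viscosity solutions of fully nonlinear equations that are uniformly elliptic along a Hörmander system, when the coefficients are only Hölder continuous, with exponent greater than $2/3$, for the Carnot–Carathéodory distance. The exponent does not depend on the step, the dimension or the ellipticity, and no convexity is assumed. For the Euclidean distance, any exponent greater than $1/2$ suffices, for arbitrary smooth vector fields. This extends the theorem of Ishii and Lions to degenerate equations. As applications we obtain a strong comparison principle and the well-posedness of Dirichlet problems on the Heisenberg group.

## 1 Introduction

This paper concerns the uniqueness of viscosity solutions of
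$$F[u]:=F(x,Xu,X^2u)=0\qquad\text{in }\Omega\subset\mathbb R^n.\tag{1.1}$$
Here $X_1,\dots,X_m$, $m\ge2$, are smooth vector fields, $Xu=(X_iu)$ and $X^2u=\frac12(X_iX_ju+X_jX_iu)$. For $0<\lambda\le\Lambda$, the Pucci operators are
$$\mathcal M^+(M)=\max_{\lambda I\le A\le\Lambda I}\operatorname{tr}(AM),\qquad \mathcal M^-(M)=-\mathcal M^+(-M).$$
We put $J(p,M)=1+|p|+|M|$ and assume that
$$F(x,p,M)-F(x,p',M')\le \mathcal M^+(M-M')+K|p-p'|,\tag{1.2}$$
$$|F(x,p,M)-F(y,p,M)|\le L\,\omega(x,y)\,J(p,M).\tag{1.3}$$
Condition (1.3) is only required locally, with one of the following two moduli:

* **(I)** $\omega=\min\{d_X(x,y)^\gamma,|x-y|^\kappa\}$, with $2/3<\gamma\le1$ and any $\kappa\in(0,1]$;
* **(E)** $\omega=|x-y|^\gamma$, with $1/2<\gamma\le 1$. In this case we set $\kappa=\gamma$.

Here $d_X\in[0,\infty]$ is the Carnot–Carathéodory distance. Under Hörmander's condition of step $s$ one has $d_X\le C|x-y|^{1/s}$ locally [NSW], so (I) simply means Hölder continuity for $d_X$. The model is the Isaacs operator
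$$\inf_a\sup_b\{\operatorname{tr}(A_{ab}(x)X^2u)+B_{ab}(x)\cdot Xu+f_{ab}(x)\}.$$

Our main result, Theorem 5.1, is that under these assumptions
$$F[u]\ge0\ge F[v]\quad\Longrightarrow\quad \mathcal M^+(X^2(u-v))+K|X(u-v)|\ge0\tag{1.4}$$
in the viscosity sense. For Hörmander systems, the weak and strong comparison principles follow.

Cutrì and Tchou [CT], whose sign convention is opposite to ours, built barriers for (1.1) on the Heisenberg group and solved Dirichlet problems by Perron's method. They took the comparison principle from Bardi and Mannucci [BM]. That result rests on the structure condition of [CIL], which for Isaacs operators is verified when the principal coefficients are Lipschitz in the *Euclidean* sense. This leaves out natural coefficients such as the $d_X$-distance from a closed set, which is in general only $C^{1/s}$.

Wang [W] treated operators independent of $x$ on Carnot groups, and Bardi and Goffi [BG] proved strong comparison for Bellman equations. The recent papers [MM, N] concern quasilinear equations whose coefficients depend only on $Xu$. For uniformly elliptic equations, Ishii and Lions [IL] obtained comparison for Hölder exponents above $1/2$, and Krylov [K] treated exponents slightly below $1/2$. Case (E) extends the Ishii–Lions range to all smooth vector fields. To our knowledge, case (I) is new for Isaacs equations even with $\gamma=1$ on the first Heisenberg group. We do not know whether $2/3$ is optimal.

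The obstacle, also stressed in [MM], is that on a group the equation is preserved by left translations, while ellipticity controls right translations. We double the variables by a horizontal right translation, much shorter than an auxiliary scale $\rho$. We convert it into a left translation only after replacing the solutions, on balls of radius at least $\rho$, by solutions of frozen equations. These are Lipschitz in all directions and almost constant along commutators. Harnack's inequality then forces both solutions to be flat near the maximum point.

This gives a stability estimate on Carnot groups *with a rate that does not depend on the step* (Section 4). We can therefore lift arbitrary vector fields to a group of such high step that the lifting error is negligible (Section 5).

The argument needs Harnack's inequality in groups of every step, and we prove it in Section 3. The strategy there is borrowed: it uses adjoint solutions, as in [FaS], and an $L\log L$ bound, as in the recent kinetic work [LMM, HZ]. The authors of [LMM] attribute their proof to the model GPT-6 Astra and report a version for groups of step two. We replace their auxiliary heat flow by a dyadic square function, in the spirit of [FKP].

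## 2 Preliminary facts

Differential inequalities are understood in the viscosity sense [CIL]. Subsolutions ($F[u]\ge f$) are upper semicontinuous, supersolutions are lower semicontinuous, and both are locally bounded. The expression $|F[u]|\le\delta J[u]$ stands for the two corresponding inequalities. We write $\mathcal P^\pm$ for the Pucci operators with constants $\lambda/2,2\Lambda$. With $|M|$ the operator norm, $\mathcal M^+(M)+\frac\lambda2|M|\le\mathcal P^+(M)$.

We use the theorem on sums [CIL, Theorem 3.2] in the following form; compare [BBM]. Suppose that $u(x)-v(y)-\Phi(x,y)$ has a local maximum, with $\Phi\in C^2$. Let $X$ and $X'$ be systems of $m$ vector fields acting on $x$ and $y$, possibly in different spaces. For each $\tau>0$ there are a limiting horizontal superjet $(p,M)$ of $u$ and a limiting horizontal subjet $(p',M')$ of $v$ such that $p=X\Phi$, $p'=-X'\Phi$ and
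$$M\xi\cdot\xi-M'\zeta\cdot\zeta\le(\xi\cdot X+\zeta\cdot X')^2\Phi+\tau(|\xi|^2+|\zeta|^2)\qquad(\xi,\zeta\in\mathbb R^m).\tag{2.1}$$
This follows by evaluating the Euclidean matrix inequality on $(\xi\cdot X,\zeta\cdot X')$ and adding the first order terms.

The next lemma is the horizontal form of an inequality of [IL].

**Lemma 2.1.** *Let $X'=X$, $\Phi=|x-y|^2/2\varepsilon$, $R=|x-y|^2/\varepsilon$ and $0<\delta\le\lambda/4$. The jets can be chosen so that $|p|\le C|x-y|/\varepsilon$, $|p-p'|\le CR$ and*
$$\mathcal M^+(M-M')+\delta(|M|+|M'|)\le C(R+\delta^2/\varepsilon).$$

*Proof.* The gradient bounds are immediate. Take $\tau=\delta^2/\varepsilon$. The right side of (2.1) is at most $C|\xi-\zeta|^2/\varepsilon+R'(|\xi|^2+|\zeta|^2)$, where $R'=CR+\tau$.

Put $M_1=M-R'I$, $M_2=M'+R'I$ and $P=M_2-M_1$. The choice $\zeta=\xi$ gives $P\ge0$. The choices $\zeta=(1\pm t)\xi$, $0<t\le1$, give $t|M_2|\le\operatorname{tr}P+Ct^2/\varepsilon$. With $t=4\delta/\lambda$ we obtain
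$$\delta(|M_1|+|M_2|)\le\lambda\operatorname{tr}P+C\delta^2/\varepsilon.$$
Since $\mathcal M^+(M-M')\le-\lambda\operatorname{tr}P+CR'$, the claim follows. ∎

**Corollary 2.1.** *Assume (1.2), and (1.3) with $\omega=|x-y|$. If $F[u]\ge f_1$ and $F[v]\le f_2$, with $f_1,f_2$ constant, then $\mathcal M^+(X^2(u-v))+K|X(u-v)|\ge f_1-f_2$.*

*Proof.* Double the variables at a strict maximum of $u-v-\varphi$, where $\varphi$ is a test function. Then $R\to0$ as $\varepsilon\to0$. Apply Lemma 2.1 with $\delta=L|x-y|+\varepsilon$. ∎

Until the end of Section 4, $G$ is the free Carnot group with $m$ generators and step $N\ge2$, in exponential coordinates. We denote by $\mathfrak g$ its Lie algebra, by $Y_i$ its left-invariant generators, by $\delta_r$ its dilations and by $Q$ its homogeneous dimension. The control distance is $d$, its balls are $B_r(x)$, and $B_r=B_r(0)$, $|g|=d(0,g)$. The Euclidean norm is $\|g\|$. On bounded sets,
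$$c\|x-y\|\le d(x,y)\le C\|x-y\|^{1/N}.$$
The projection $z:G\to\mathbb R^m$ onto the first layer is a homomorphism, with $Yz=I$ and $Y^2z=0$. For $\xi\in\mathbb R^m$ we write $e^\xi=\exp(\xi\cdot Y)$. Constants $c,C$ may depend on $G,\lambda,\Lambda$ and on the bounds and exponents in the hypotheses.

We use three known facts.

* Every $g$ is a product of at most $C$ factors $e^{\xi}$ with $|\xi|\le C|g|$ [FoS, Lemma 1.40].
* For a constant matrix $A_0>0$, the operator $-\operatorname{tr}(A_0Y^2)$ has a positive fundamental solution $\Gamma$, smooth off $0$ and homogeneous of degree $2-Q$ [F]. Since $G$ is free, these operators are conjugate by automorphisms. Hence the bounds for $\Gamma$ are uniform over $\mathcal E=\{\frac\lambda2I\le A_0\le2\Lambda I\}$.
* There are $\tau\in(0,1)$ and finitely many dyadic systems, that is, nested Borel partitions of $G$, with the following properties [HK]. A cube of level $l$ has diameter at most $C\tau^l$ and contains a ball of radius $c\tau^l$. Each $B_r(x)$ lies in a cube of one of the systems with $\tau^l\approx r$.

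We solve auxiliary Dirichlet problems in a lens, as in [B]. Fix $s_0\le1$ with $\{\|x\|\le s_0\}\subset B_{1/2}$. For small $t_0>0$, set
$$\phi_\pm=t_0(s_0^2-\|x\|^2)\mp z_1,\qquad\phi=\min\phi_\pm,\qquad D=\{\phi>0\}.$$
Let $h$ be $\phi_\pm$, or $\phi_\pm+t_0\|x-y\|^2$ with $y\in\partial D$. In $D$ we have $\frac12\le|Yh|\le2$, $|Y^2h|\le C$ and $0<h\le Ct_0$. If $f(t)=\log t$, or $f(t)=t^s$ with $0<s\le\frac12$, then $f'\le2t|f''|$. We can therefore fix $t_0$ so that
$$\mathcal P^+(Y^2f(h))+|Yf(h)|\le-\tfrac\lambda{16}|f''(h)|\quad\text{in }D.\tag{2.2}$$

**Lemma 2.2.** *Let $H$ satisfy (1.2) with $\mathcal P^+$ in place of $\mathcal M^+$ and $K=1$, and (1.3) with $\omega=\|x-y\|$. Assume $|H(x,0,0)|\le K_0$. Then comparison holds for $H$ in $D$.*

*If $|\psi(x)-\psi(y)|\le A\|x-y\|^s$ on $\overline D$, with $A\ge1$ and $0<s\le1$, there is $w\in C(\overline D)$ with $H[w]=0$ and*
$$|w|\le\max|\psi|+C,\qquad|w-\psi|\le CA\phi^{s/2}.$$
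*The constant $C$ does not depend on $L$.*

*Proof.* Comparison follows from Corollary 2.1, because $\sqrt{\phi_+}$ is a strict supersolution by (2.2). The same function bounds $w$.

At $y\in\partial D$, choose the sign for which $\phi_\pm(y)=0$, and let $h=\phi_\pm+t_0\|x-y\|^2$. By (2.2), the functions $\psi(y)\pm CAh^{s/2}$ are upper and lower barriers. Perron's method gives $w$. The last estimate follows from $\operatorname{dist}_{\rm Eucl}(x,\partial D)\le C\phi(x)$. ∎

For $x\in D$ put
$$r_x=\phi(x)/4,\qquad T_x(g)=x\,\delta_{r_x}g,\qquad b=\log\phi_++\log\phi_-,\qquad b_x=b\circ T_x-b(x).$$
We have $\phi\ge\phi(x)/2$ on $T_x(B_1)$, and (2.2) gives
$$\|b_x\|_{C^2(B_1)}\le C,\qquad\mathcal P^+(Y^2b_x)+r_x|Yb_x|\le-c\quad\text{in }B_1.\tag{2.3}$$

**Lemma 2.3.** *Let $w\in C(\overline D)$, $e>0$ and $0<d_0<1/2$. Suppose that $w\le e$ where $\phi\le d_0$. Suppose also that there is no $x\in D$ for which $w\circ T_x-eb_x$ attains its maximum over $B_1$ at $0$. Then $w\le Ce\log(1/d_0)$.*

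*Proof.* The maximum of $w-eb$ over $\{\phi\ge d_0/2\}$ must be attained where $\phi\le d_0$. There $w-eb\le e+2e\log(2/d_0)$. Finally, $b\le0$. ∎

## 3 Harnack inequality for the extremal operators

### 3.1 A barrier function

**Lemma 3.1.** *Let $O\subset G$ be open and connected, $B\subset O$ a ball and $S\subset O$ compact. There is $0\le\psi\in C_c^2(O)$, positive on $S$, such that $\mathcal P^-(Y^2\psi)\ge\mathbf 1_S-C\mathbf 1_B$.*

*Proof.* Call $0\le\psi\in C_c^2(O)$ *good* if $\mathcal P^-(Y^2\psi)\ge0$ outside $B$. Good functions form a convex cone. Let $O'$ be the union of $B$ and the open set of points where, for some good $\psi$, both $\psi$ and $\mathcal P^-(Y^2\psi)$ are positive. Finite sums prove the lemma for compact subsets of $O'$. It remains to show that $O'=O$.

Suppose that a ball $\{\|x-x_1\|<s\}\subset O'$ touches $O\setminus O'$ at $y$, and that $Y\|x-x_1\|^2\ne0$ at $y$. Put
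$$h=s^2-\|x-x_1\|^2-\|x-y\|^2+t.$$
Let $\chi\in C_c^\infty(O)$ be a cutoff equal to $1$ on a small ball $B'$ about $y$. For small $t>0$, in $B'$ we have
$$\mathcal P^-(Y^2h_+^3)\ge3h_+(\lambda|Yh|^2-Ch_+)\ge0,$$
with strict inequality at $y$. The part of the support of $\chi h_+^3$ outside $B'$ is compact in $O'$. Adding a large good function therefore makes $\chi h_+^3$ good. Hence $y\in O'$, which is a contradiction.

Thus each $Y_i$ is orthogonal to all exterior normals of $O\setminus O'$. By Bony's theorem [B, Théorème 2.1], this set is invariant under the flows of the $Y_i$ in $O$. By Chow's theorem it is empty. ∎

A Radon measure $\mu\ge0$ is an *adjoint solution* in $O$ if, for some Borel map $A:O\to\mathcal E$,
$$\int\operatorname{tr}(AY^2\psi)\,d\mu=0\qquad\text{for all }\psi\in C_c^2(O).$$
Let $\mu$ be an adjoint solution in $B_{3r}(x)$, and let $w\ge0$ satisfy $\mathcal P^-(Y^2w)\le0$ there. We integrate the rescaled barrier against $\mu$, and we compare $w$ with it, adding a small multiple of $|z|^2$ for strictness. This gives
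$$\mu(B_{2r}(x))\le C\mu(B_r(x)),\qquad\inf_{B_{2r}(x)}w\ge c\inf_{B_r(x)}w.\tag{3.1}$$

### 3.2 Adjoint solutions

**Lemma 3.2.** *There is $R_0$ such that every adjoint solution in $B_{R_0}$ with $\mu(B_1)=1$ has a density $f$ in $B_1$, with $\int_{B_1}f\log(1+f)\le C$.*

*Proof.* Let $\mathcal T(x,r)$ consist of the $\psi\in C_c^3(B_r(x))$ for which $g\mapsto\psi(x\delta_rg)$ has $C^3$ norm at most $1$. Let $\mathcal L(x,r)$ consist of the functions supported in $B_r(x)$ that are $r^{-1}$-Lipschitz for $d$. Define $\mathsf m(x,r)=r^{-Q}\mu(B_r(x))$ and
$$\mathsf a(x,r)=r^{-Q}\sup_{\psi\in\mathcal T(x,r),\ \int\psi\,dx=0}\Big|\int\psi\,d\mu\Big|,\qquad \mathsf b(x,r)=r^{-Q}\min_{A_0\in\mathcal E}\sup_{\psi\in\mathcal L(x,r)}\Big|\int\psi(A-A_0)\,d\mu\Big|.$$
Note that $\mathsf a\le\mathsf m$. Below, $x\in B_2$.

*First step.* We claim that for $R\ge8$ and $Rr\le1$, with $C$ independent of $R$,
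$$\mathsf a(x,r)\le\frac CR\mathsf a(x,Rr)+C_R\mathsf b(x,Rr),\qquad \mathsf m(x,Rr)\le C\mathsf m(x,r)+C_R\mathsf b(x,Rr).\tag{3.2}$$
Rescale to $x=0$, $r=1$. Let $A_0$ attain the minimum in $\mathsf b(0,R)$, and let $L_0=\operatorname{tr}(A_0Y^2)$. The adjoint equation gives
$$\Big|\int L_0\Psi\,d\mu\Big|\le C_R\|\Psi\|_{C^3}\,\mathsf b(0,R)\qquad\text{for }\Psi\in C_c^3(B_R).\tag{3.3}$$

Let $\psi\in\mathcal T(0,1)$ have mean zero. On $B_R\setminus B_{R/4}$, the function $\psi*\Gamma$ and its derivatives at scale $R$ are $O(R^{1-Q})$. Take $\Psi=\chi\cdot(\psi*\Gamma)$, where $\chi$ is a cutoff between $B_{R/2}$ and $B_R$. Then $L_0\Psi=-\psi+\psi'$, where $\psi'\in CR^{-Q-1}\mathcal T(0,R)$ has mean zero. This proves the first inequality.

For the second, let $\Theta$ be smooth and concave, with $\Theta(t)=t$ for $t\le\sup_{|g|\ge1/2}\Gamma$ and $\Theta$ constant for large $t$. Then $k=-L_0\Theta(\Gamma)$ is a smooth probability density supported in $B_1$, with uniformly bounded derivatives. In particular, $k\ge c$ on some ball of radius $c$. Apply (3.3) to
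$$\Psi=\Theta(\Gamma)-R^{2-Q}\Theta(\Gamma\circ\delta_{1/R}),\qquad L_0\Psi=R^{-Q}k\circ\delta_{1/R}-k.$$
By doubling, $\int R^{-Q}k\circ\delta_{1/R}\,d\mu\ge c\,\mathsf m(0,R)$. This proves (3.2).

Put $\mathcal A=\mathsf a^2/\mathsf m$ and $\mathcal B=\mathsf b^2/\mathsf m$. If $C_R\mathsf b(x,Rr)\le\frac12\mathsf m(x,Rr)$, then (3.2) yields
$$\mathcal A(x,r)\le CR^{-2}\mathcal A(x,Rr)+C_R'\mathcal B(x,Rr).$$
Otherwise $\mathcal A(x,r)\le R^Q\mathsf m(x,Rr)\le C_R'\mathcal B(x,Rr)$. Fix $R$ with $CR^{-2}\le\frac12$, and set $r_j=R^{-j}$. Summing, we obtain
$$\sum_{j\ge0}\mathcal A(x,r_j)\le C+C\sum_{j\ge0}\mathcal B(x,r_j).\tag{3.4}$$

*Second step.* For each dyadic system, let $\Delta_l$ be the difference between the $\mu$-conditional expectations of $A$ at levels $l+1$ and $l$. Take a cube $S\supset B_r(x)$ of level $l_0$, with $\tau^{l_0}\approx r$, and let $A_0$ be the $\mu$-mean of $A$ on $S$. Since $\Delta_l$ has mean zero on cubes of level $l$, for $\psi\in\mathcal L(x,r)$ we have
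$$\Big|\int\psi(A-A_0)\,d\mu\Big|\le C\sum_{l\ge l_0}\tau^{l-l_0}\int_S|\Delta_l|\,d\mu.$$
By Cauchy–Schwarz and doubling,
$$\mathcal B(x,r)\le Cr^{-Q}\sum_{\text{systems}}\ \sum_{\tau^l\le Cr}\frac{\tau^l}r\int_{B_{Cr}(x)}|\Delta_l|^2\,d\mu.$$
Martingale differences are orthogonal and $A$ is bounded, so $\sum_{\tau^l\le C}\int_{B_C}|\Delta_l|^2d\mu\le C$. Integrating in $x$ and summing over $r=r_j$, we see that (3.4) has a majorant whose integral over $B_2$ is at most $C$.

*Third step.* Let $\eta$ be a smooth probability density supported in $B_{1/8}$, and let $\eta_j$ be its dilate by $r_j$. Define
$$k_j=\lim_{i\to\infty}\eta_i*\cdots*\eta_{j+1}*\eta_j,\qquad\mu_j=\mu*k_j.$$
The $k_j$ are dilates of one smooth density supported in $B_{1/4}$, and $\mu_j=\mu_{j+1}*\eta_j$. For $d(x,x')\le r_j/8$, doubling and the definition of $\mathsf a$ give
$$\mu_{j+1}(x')\ge c\,\mathsf m(x,r_j),\qquad|\mu_{j+1}(x')-\mu_j(x)|\le C\mathsf a(x,r_j).$$
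The function $\Phi(t)=t\log(1+t)\ge0$ satisfies $0\le\Phi''\le2/t$. Taylor's formula at $\mu_j(x)$ therefore gives
$$\Phi(\mu_{j+1})*\eta_j\le\Phi(\mu_j)+C\mathcal A(\cdot,r_j).$$
Let $s_0'=2$ and $s'_{j+1}=s'_j-r_j/8>1$. The integral of the left side over $B_{s'_j}$ is at least $\int_{B_{s'_{j+1}}}\Phi(\mu_{j+1})$. By the second step, $\int_{B_1}\Phi(\mu_j)\le C$ for all $j$. Since $\mu_j\rightharpoonup\mu$ and $\Phi$ is convex and superlinear, the lemma follows. ∎

**Corollary 3.1.** *Let $\mu$ be an adjoint solution in a sufficiently large fixed dilate of a dyadic cube $S_0$. If $E\subset S_0$ and $|E|\ge\sigma|S_0|$, then $\mu(E)\ge c(\sigma)\mu(S_0)$.*

*Proof.* By Lemma 3.2 and doubling, there is $\epsilon_0>0$ such that a set of density at least $1-\epsilon_0$ in a subcube $S$ carries at least half of $\mu(S)$.

Suppose that $E$ has smaller density in $S_0$. Let $E'$ be the union of the parents of the maximal subcubes in which $E$ has density at least $1-\epsilon_0$. Then $|E|\le(1-\epsilon_0)|E'|$ and $\mu(E')\le C\mu(E)$. This operation can be repeated at most $C(\sigma)$ times. ∎

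### 3.3 Hölder and Harnack estimates

**Lemma 3.3.** *Let $w\in C(B_3)$ satisfy $w\ge0$, $\mathcal P^-(Y^2w)\le0$ and $|\{w>1\}\cap B_1|\ge|B_1|/2$. Then $w\ge c$ in $B_1$.*

*Proof.* Fix $x_0\in B_1$. Choose a continuous $0\le f\le1$, supported in $\{w>1\}$, with $|\{f=1\}\cap B_1|\ge|B_1|/3$. We claim that, for a small universal $c_1>0$, there is $\psi\in C^2(G)$ such that
$$\mathcal P^-(Y^2\psi)+f>0\ \text{ on }\overline B_2,\qquad\psi<0\ \text{ on }\partial B_2,\qquad\psi(x_0)>c_1.$$
Suppose not. Then the affine space of triples $(\operatorname{tr}(AY^2\psi)+f,\,-\psi,\,\psi(x_0)-c_1)$ misses the open positive cone of $C(\overline B_2\times\mathcal E)\times C(\partial B_2)\times\mathbb R$. Hahn–Banach and disintegration give measures $\mu,\nu\ge0$ and a number $t\ge0$, not all zero, and a Borel map $A:\overline B_2\to\mathcal E$, with
$$\int\operatorname{tr}(AY^2\psi)\,d\mu=\int_{\partial B_2}\psi\,d\nu-t\psi(x_0)\quad\text{for all }\psi,\qquad\int f\,d\mu\le tc_1.$$
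Testing with $1$ and $|z|^2$ shows that $t>0$, so we take $t=1$.

The measure $\mu$ is an adjoint solution in $B_2\setminus\{x_0\}$. Remove a small fixed ball about $x_0$ from $\{f=1\}\cap B_1$. The remaining set has density at least $c$ in some cube $S_0$ of a fixed fine level, and Corollary 3.1 applies to this cube. Testing with the barrier of Lemma 3.1, for $O=B_2$, $S=\overline B_1$ and $B\subset S_0$, gives $\mu(S_0)\ge c$. Only finitely many cubes occur. Hence $\int f\,d\mu\ge c$, which is a contradiction for small $c_1$.

The function $\psi+C|z|^2$ has no interior maximum, so $\psi\le C_1$ in $B_2$. At a positive maximum of $\psi/C_1-w$ we would have $w<1$, hence $f=0$ and $\mathcal P^-(Y^2\psi)>0$. This is impossible. Thus $w(x_0)\ge c_1/C_1$. ∎

**Proposition 3.1.** *Let $w\in C(B_1)$.*

*(a) Suppose $|w|\le1$, $\mathcal P^-(Y^2w)\le K_0(1+|Yw|)$ and $\mathcal P^+(Y^2w)\ge-K_0(1+|Yw|)$. Then $|w(x)-w(y)|\le C\|x-y\|^\alpha$ in $B_{1/2}$, for some universal $\alpha\in(0,1)$.*

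*(b) Suppose $w\ge0$, $\mathcal P^-(Y^2w)\le f$ and $\mathcal P^+(Y^2w)\ge-f$, with $f\ge0$ constant. Then $\sup_{B_{1/8}}w\le C(w(0)+f)$.*

*Proof.* (a) Rescale $B_{3r}(x)$ to $B_3$, and set $v=(w-\inf w)/(\operatorname{osc}w+r)$. Replacing $v$ by $1-v$ if necessary, we have $v>1/3$ on half of $B_1$ and $\mathcal P^-(Y^2v)\le Cr(1+|Yv|)$. Then $1-e^{-v}+Cr(9-|z|^2)$ is a supersolution. For small $r$, Lemma 3.3 gives
$$\operatorname{osc}_{B_r(x)}w\le(1-c)(\operatorname{osc}_{B_{3r}(x)}w+r).$$
Iteration proves (a).

(b) Iterate (3.1) for the supersolution $w+Cf(1-|z|^2)$. For some $\vartheta>0$ this gives
$$w(0)+Cf\ge cr^\vartheta\inf_{B_r(y)}w\qquad(|y|,r\le1/4).$$
Let $y$ maximize $(\frac14-|y|)^\vartheta w(y)$ on $\overline B_{1/4}$, and let $r=(\frac14-|y|)/2$. We may assume $w(y)>f$. On $B_r(y)$ we have $w\le2^\vartheta w(y)$, so (a) gives $w\ge w(y)/2$ on $B_{cr}(y)$. Hence $r^\vartheta w(y)\le C(w(0)+f)$. ∎

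## 4 A stability estimate on Carnot groups

### 4.1 Frozen operators

A *frozen operator* is a function $F_0(z,M)$ that satisfies (1.2) and
$$|F_0(z,0)|\le K_0,\qquad|F_0(z,M)-F_0(z',M)|\le K_0|z-z'|(1+|M|).$$
It acts by $F_0[w]=F_0(z(x),Y^2w)$. We call it *constant* if it does not depend on $z$. Only constant operators are needed in case (I). The *vertical oscillation* of a function is
$$\nu(w;B)=\sup\{|w(x)-w(y)|:\ x,y\in B,\ z(x)=z(y)\}.$$

**Lemma 4.1.** *There is $r_1>0$ such that every bounded solution of $F_0[w]=0$ in $B_1$ satisfies*
$$|w(x)-w(y)|\le C\|x-y\|\,\nu(w;B_1)\qquad\text{for }x,y\in B_{r_1},\ z(x)=z(y).$$
*If $F_0$ is constant, then also $|w(x)-w(y)|\le C\|x-y\|\operatorname{osc}_{B_1}w$ for all $x,y\in B_{r_1}$.*

*Proof.* We follow [CC, §5.3]. Take a unit vector $Z\in[\mathfrak g,\mathfrak g]$ in the first case and $Z\in\mathfrak g$ in the second. Let $A$ be the corresponding oscillation of $w$. The function $w(\exp(tZ)\,\cdot)$ solves the same equation. By Corollary 2.1, Proposition 3.1(a) applies to every multiple of $w_t=w(\exp(tZ)\,\cdot)-w$.

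Suppose that $|w_t|\le CA|t|^\sigma$ on a ball for small $t$. This holds for $\sigma=0$. On a smaller ball we then have
$$|w_{2t}-2w_t|=|w_t(\exp(tZ)\,\cdot)-w_t|\le CA|t|^{\sigma+\alpha}.$$
We may assume $1/\alpha\notin\mathbb N$. Dyadic summation improves $\sigma$ to $\min(\sigma+\alpha,1)$, and finitely many steps give $\sigma=1$. Finally, write $y=\exp(tZ)x$ with $|t|\le C\|x-y\|$. ∎

We need an almost linear rate in Caffarelli's approximation method [C].

**Lemma 4.2.** *Let $0<\beta<1$, and fix $r_0$ with $B_{r_0}\subset D$. Let $u\in C(B_1)$ satisfy $|u|\le1$ and $|F_0[u]|\le\delta J[u]$, with $\delta>0$ small. Then there is a solution of $F_0[\bar u]=0$ in $B_{r_0}$ with $|u-\bar u|\le C\delta^\beta$.*

*Proof.* Fix $\beta<\beta_1<1$. We use the estimate
$$|w(x)-w(y)|\le C\|x-y\|^{\beta_1}\quad\text{in a fixed ball }\overline B_{r_2},\tag{4.1}$$
for uniformly bounded solutions of frozen equations in $B_1$. For constant operators it follows from Lemma 4.1. For the others it is proved in Remark 4.1, using only the constant case of the present lemma.

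By Proposition 3.1 and Lemma 2.2, there is a solution $\bar u$ in $D$ with $|u-\bar u|\le C\phi^{\alpha/2}$. Put $e=\delta^{\beta_1}$. We claim that, for a large fixed $A$, no function $(u-\bar u)\circ T_x-Aeb_x$ attains its maximum at $0$.

Suppose that one does. The functions $u_1=u\circ T_x$ and $\bar u_1=\bar u\circ T_x$ satisfy the same inequalities as $u$ and $\bar u$, with the frozen operator $F_1(z,M)=r_x^2F_0(z(x)+r_xz,M/r_x^2)$. Let
$$\chi=Aeb_x+A_1e\|g\|^2,\qquad\varepsilon=\delta^2/e.$$
Maximize $u_1(g)-\chi(g)-\bar u_1(g')-\|g-g'\|^2/2\varepsilon$ over $\overline B_{r_2}\times\overline B_{r_2}$.

Comparing with $(g,g)$ and using (4.1), we get $\|g-g'\|\le C\delta$. Comparing with $(0,0)$, we get $A_1\|g\|^2\le C$. Thus, for a large fixed $A_1$ and small $\delta$, both points are interior.

Apply Lemma 2.1 to $u_1-\chi$ and $\bar u_1$, with a fixed multiple of $\delta$. Since $\delta|p|\le Ce$, subtracting the viscosity inequalities and using (2.3) gives
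$$\begin{aligned}0&\le\mathcal M^+(Y^2\chi)+\mathcal M^+(M-M')+C\delta\big(1+|p|+|M|+|M'|+\|\chi\|_{C^2}\big)\\&\le(-cA+C\delta A+CA_1+C)\,e.\end{aligned}$$
This is false for large $A$ and small $\delta$, which proves the claim.

Lemma 2.3, with $d_0=c\delta^{2/\alpha}$, now gives $u-\bar u\le C\delta^{\beta_1}\log(1/\delta)\le C\delta^\beta$. The lower bound is symmetric. ∎

### 4.2 Horizontal and vertical oscillation

Let $F$ be a continuous operator on $B_1\subset G$ that satisfies (1.2) with a gradient constant $k\le1$. Assume that, for some $\rho\ge0$,
$$|F(x,0,0)|\le K_0,\qquad|F(x,\cdot)-F(y,\cdot)|\le K_0(\omega(x,y)+\rho)J.\tag{4.2}$$
Here $\omega=d(x,y)^\gamma$ in case (I) and $\omega=\|x-y\|^\gamma$ in case (E). In both cases $\omega\le Cd^\gamma$. A *$\rho$-solution* is a continuous function $u$ with
$$|u|\le K_0,\qquad|F[u]|\le K_0\rho J[u].$$
These conditions are preserved, up to a fixed multiple of $K_0$, by the rescalings $T_x$. The gradient constant becomes $kr_x$.

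Fix $\beta\in(0,1)$, and let $\ell$ and $\rho$ be small. Take $x_0,x_1\in B_{3/4}$ with $d(x_0,x_1)\le\ell$, and $p\in\mathbb R^m$. Put
$$U(g)=u(x_1g)-u(x_1)-p\cdot z(g),\qquad E\ge\max\{\sup_{B_\ell}|U|,\ \ell^2(1+|p|)\}.$$
Then $U\circ\delta_\ell/E$ satisfies the hypothesis of Lemma 4.2, with $\delta=C(\ell+\rho)^\gamma$ and the constant operator $\ell^2E^{-1}F(x_0,p,EM/\ell^2)$. Hence there is $\bar U$ such that
$$F(x_0,p,Y^2\bar U)=0,\qquad|U-\bar U|\le C(\ell+\rho)^{\beta\gamma}E\quad\text{in }B_{r_0\ell}.\tag{4.3}$$

**Lemma 4.3.** *For small $\rho$, every $\rho$-solution satisfies $\operatorname{osc}_{B_\ell(x)}u\le C\ell^\beta$ for $x\in B_{3/4}$ and $0<\ell\le1/4$.*

*Proof.* Use (4.3) with $p=0$ and $E(\ell)=\operatorname{osc}_{B_\ell(x)}u+\ell^2$. Lemma 4.1 gives
$$E(t\ell)\le C\big(t+(\ell+\rho)^{\beta\gamma}\big)E(\ell)\qquad(t\le r_0r_1).$$
Choosing first $t$ and then $\ell,\rho$ small, we get $E(t\ell)\le t^\beta E(\ell)$. Now iterate. ∎

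**Remark 4.1.** Bounded solutions of any frozen equation are $0$-solutions. Given $x,y$ near $0$, put $y'=xe^{z(y)-z(x)}$. Then $d(x,y')\le\|x-y\|$, $z(y')=z(y)$ and $\|y'-y\|\le C\|x-y\|$. Lemmas 4.3 and 4.1 therefore give (4.1). This completes the proof of Lemma 4.2.

Set $\gamma_*=\gamma$ in case (I) and $\gamma_*=1$ in case (E).

**Lemma 4.4.** *For small $\rho$, every $\rho$-solution satisfies $\nu(u;B_\ell(x))\le C\ell^{\beta(1+\gamma_*)}$ for $x\in B_{3/4}$ and $\rho\le\ell\le1/4$.*

*Proof.* Let $\ell\ge\rho$ be small and let $E=C\ell^\beta$. We show that $\tilde u(g)=(u(x\delta_\ell g)-u(x))/E$ is within $C\ell^{\beta\gamma_*}$ of a solution of a frozen equation in $B_{r_0}$. In case (I) this is (4.3).

In case (E), put $\tilde F(g,M)=\ell^2E^{-1}F(x\delta_\ell g,0,EM/\ell^2)$. If $g,g'\in B_2$ and $|z(g)-z(g')|\le2\ell$, then $\|x\delta_\ell g-x\delta_\ell g'\|\le C\ell^2$. Since $\gamma>1/2$ and $\rho\le\ell$, it follows that
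$$|\tilde F(g,M)-\tilde F(g',M)|\le C\ell(1+|M|).$$
Mollifying $z\mapsto\tilde F(e^z,M)$ at scale $\ell$ thus gives a frozen operator $F_0$ with $|F_0[\tilde u]|\le C\ell J[\tilde u]$. Lemma 4.2 applies.

Two points of $B_t$ with the same projection $z$ are at Euclidean distance at most $Ct^2$. In both cases, Lemma 4.1 therefore yields
$$\nu(u;B_{t\ell}(x))\le Ct^2\nu(u;B_\ell(x))+C\ell^{\beta(1+\gamma_*)}.$$
Since $\beta(1+\gamma_*)<2$, we fix $t$ small and iterate down to the scale $\rho$. ∎

### 4.3 The main estimate

The conditions on $\gamma$ in (I) and (E) say exactly that $2-\gamma_*<2\gamma$. Choose $a$ strictly between these two numbers. Then choose $\beta\in(\frac12,1)$ and $\theta\in(0,\frac12)$ such that
$$\beta(a+1+\gamma_*)\ge3+2\theta,\qquad\beta\gamma-a/2\ge2\theta.\tag{4.4}$$
In particular, $a\beta>1+2\theta$. These numbers do not depend on $G$.

**Proposition 4.1.** *Let $u,v$ be $\rho$-solutions for the same $F$. Let $\varphi$ satisfy*
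$$\|\varphi\|_{C^2(B_1)}\le K_0,\qquad\mathcal M^+(Y^2\varphi)+k|Y\varphi|\le-1/K_0.$$
*If $0<\rho\le\rho_0(G,\lambda,\Lambda,K_0,\gamma)$, then $u-v-\rho^\theta\varphi$ does not attain its maximum over $B_1$ at $0$.*

*Proof.* Suppose that it does.

*First step: horizontal doubling.* Let $\varphi_1=\varphi+c\|x\|^2$, with $c$ so small that $\mathcal M^+(Y^2\varphi_1)+k|Y\varphi_1|\le-1/2K_0$. Put $\varepsilon=\rho^a$. Let $(x_0,h)$ maximize
$$u(xe^h)-v(x)-\rho^\theta\varphi_1(x)-|h|^2/2\varepsilon\qquad\text{over }|x|\le\tfrac14,\ |h|\le\tfrac14.$$
Compare with $(x_0,0)$ and use Lemma 4.3. This gives $|h|^2\le C\varepsilon|h|^\beta$, so
$$|h|\le C\varepsilon^{1/(2-\beta)}\le C\rho^{a\beta}\le C\rho^{1+2\theta}.\tag{4.5}$$
Comparison with $(0,0)$ gives $c\rho^\theta\|x_0\|^2\le C|h|^\beta$. Hence $x_0\in B_{1/8}$ for small $\rho$.

Set $p=h/\varepsilon$ and $q=\rho^\theta Y\varphi_1(x_0)$. Since $\beta>1/2$, we have $1+|p|+|q|\le\varepsilon^{-1/2}$ for small $\rho$. Define
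$$\begin{aligned}U(g)&=u(x_0e^hg)-u(x_0e^h)-p\cdot z(g),\\ V(g)&=v(x_0g)-v(x_0)-(p-q)\cdot z(g),\\ \chi(g)&=\rho^\theta\big(\varphi_1(x_0g)-\varphi_1(x_0)\big)-q\cdot z(g).\end{aligned}$$
Note that $|\chi(g)|\le C|g|^2$. Comparison with $(x_0g,h+\xi)$ gives, for small $g$ and $\xi$,
$$U(e^{-h}ge^{h+\xi})-V(g)\le\chi(g)+|\xi|^2/2\varepsilon.\tag{4.6}$$

*Second step: removal of the conjugation.* For $\rho\le\ell\le\ell_0$, with $\ell_0$ small and fixed, put
$$H(\ell)=\ell^{-2}\sup_{B_\ell}(|U|+|V|)+\varepsilon^{-1/2},\qquad\sigma=\sigma(\ell)=\ell^{\beta\gamma}H(\ell)+\rho^{2\theta}.$$
Apply (4.3) with $E=\ell^2H(\ell)$. We obtain $\bar U,\bar V$ in $B_{r_0\ell}$, within $C\ell^2\sigma$ of $U,V$, such that
$$F(x_0,p,Y^2\bar U)=0=F(x_0,p-q,Y^2\bar V).$$
By Corollary 2.1, the difference $w=\bar U-\bar V$ satisfies
$$\mathcal M^+(Y^2w)\ge-k|q|,\qquad\mathcal M^-(Y^2w)\le k|q|,\qquad|w(0)|\le C\ell^2\sigma.\tag{4.7}$$

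Let $|g|,|\xi|\le c\ell$. The points $e^{-h}ge^{h+\xi}$ and $ge^\xi$ have the same projection $z$. By the smoothness of the group law, their images under $\delta_{1/\ell}$ are at Euclidean distance at most $C|h|/\ell$. Lemmas 4.1 and 4.4 show that the values of $\bar U$ at these points differ by at most
$$C\frac{|h|}\ell\big(\ell^{\beta(1+\gamma_*)}+\ell^2\sigma\big)\le C\ell^2\sigma.$$
Here we used (4.5), $\ell\ge\rho$ and the first inequality in (4.4). Thus (4.6) becomes
$$\bar U(ge^\xi)-\bar V(g)\le\chi(g)+|\xi|^2/2\varepsilon+C\ell^2\sigma\qquad(|g|,|\xi|\le c\ell).\tag{4.8}$$

*Third step: flatness.* With $\xi=0$, (4.8) says that $C\ell^2(1+\sigma)-w\ge0$ in $B_{c\ell}$. By (4.7) and Harnack's inequality, $|w|\le C\ell^2(1+\sigma)$ in a smaller ball $B_{c'\ell}$. Insert this in (4.8), for the pairs $(g,\xi)$ and $(ge^\xi,-\xi)$. We get
$$|\bar U(ge^\xi)-\bar U(g)|\le C\ell^2(1+\sigma)+|\xi|^2/2\varepsilon\qquad(g,\,ge^\xi\in B_{c'\ell}).$$

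For a fixed small $t$, each point of $B_{t\ell}$ is joined to $0$ inside $B_{c'\ell}$ by at most $C$ horizontal segments. Divide each segment into $j=\lceil(\varepsilon(1+\sigma))^{-1/2}\rceil$ equal parts. In $B_{t\ell}$ we obtain
$$|\bar U-\bar U(0)|\le C\ell^2\Big(j(1+\sigma)+\frac1{j\varepsilon}\Big)\le C\ell^2\Big(1+\sigma+\sqrt{(1+\sigma)/\varepsilon}\Big).$$
The same bound follows for $|\bar U|$, $|\bar V|$, $|U|$ and $|V|$. Put $S(\ell)=\varepsilon^{-1/2}+\ell^{\beta\gamma}/\varepsilon$. If $\ell_0$ is small, Young's inequality gives
$$H(t\ell)\le C\Big(\varepsilon^{-1/2}+\ell^{\beta\gamma}H(\ell)+\sqrt{\ell^{\beta\gamma}H(\ell)/\varepsilon}\Big)\le\frac t2H(\ell)+CS(\ell).$$
Since $S(t\ell)\ge tS(\ell)$, we have
$$\frac{H(t\ell)}{S(t\ell)}\le\frac12\,\frac{H(\ell)}{S(\ell)}+C.$$
Start from the scale $t^{-i}\rho\in(t\ell_0,\ell_0]$, where $H\le C\varepsilon^{-1/2}$. Iteration gives $H(\rho)\le CS(\rho)$. By the second inequality in (4.4),
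$$\sigma(\rho)\le C\big(\rho^{\beta\gamma-a/2}+\rho^{2\beta\gamma-a}+\rho^{2\theta}\big)\le C\rho^{2\theta}.$$

*Fourth step: conclusion.* Take $\ell=\rho$. By (4.7) and (4.8),
$$w-\chi\le C\rho^{2+2\theta}\ \text{ in }B_{c\rho},\qquad(w-\chi)(0)\ge-C\rho^{2+2\theta}.$$
For any fixed $c_1>0$ and small $\rho$, the function $w-\chi-c_1\rho^{2+\theta}\|\delta_{1/\rho}g\|^2$ therefore has an interior maximum. At this point (4.7) gives
$$0\le\mathcal M^+(Y^2\chi)+k|q|+Cc_1\rho^\theta\le\rho^\theta\Big(-\frac1{2K_0}+C\rho+Cc_1\Big).$$
This is a contradiction when $c_1$ and $\rho$ are small. ∎

## 5 Comparison principle and Dirichlet problems

### 5.1 Arbitrary vector fields

**Theorem 5.1.** *Let $X_1,\dots,X_m$ be smooth vector fields on $\Omega$. Let $F$ satisfy (1.2), and (1.3) with (I) or (E). If $F[u]\ge f_1$ and $F[v]\le f_2$, with $f_1,f_2\in C(\Omega)$, then*
$$\mathcal M^+(X^2(u-v))+K|X(u-v)|\ge f_1-f_2\quad\text{in }\Omega.$$

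*Proof.* Suppose that the conclusion fails at $x_*$ for a test function $\varphi$. Replace $v$ by $v+\varphi$ and subtract a constant from $F$. We may then assume that $u-v$ has a strict maximum at $x_*$ over a closed ball $\overline O$ centred there, and that
$$F[u]\ge2\eta,\qquad F[v]\le-2\eta\qquad\text{in }O,$$
for some $\eta>0$. Since $\theta$ does not depend on the group, we can choose the step $N$ of $G$ so that
$$(N-1)\kappa\theta>2.\tag{5.1}$$
For small $\ell>0$, put $\mu=\ell^{N-1}$ and $\rho=\mu^\kappa$.

*First step: regularization.* For a small $\sigma>0$, to be fixed independently of $\ell$, let $P(\zeta)=\sigma\log(1+|\zeta|^2/\mu^2)$. Define
$$u^\mu(x)=\max_{y\in\overline O}\,\{u(y)-P(y-x)\},\qquad v_\mu(x)=\min_{y\in\overline O}\,\{v(y)+P(y-x)\}.$$
These functions are $\sigma/\mu$-Lipschitz, and the extremal points satisfy $|y-x|\le C_\sigma\mu$. By semicontinuity, the maximum points $x_\mu$ of $u^\mu-v_\mu$ over $\overline O$ tend to $x_*$.

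*Second step: lifting.* We follow the idea of [RS]. Let $\{Y_I\}$ be a basis of $\mathfrak g$ made of commutators, and let $X_I$ be the same commutators of the $X_i$. For $g=\exp(\sum g_IY_I)$ near $0$, set
$$\pi(g)=\exp\Big(\sum g_IX_I\Big)(x_\mu).$$
By the Campbell–Hausdorff formula, the Taylor series of $\pi(g\exp(tY_i))-\exp(tX_i)\pi(g)$ at $(g,t)=(0,0)$ contains only monomials of homogeneous degree greater than $N$. Hence $R_i=Y_i\pi-X_i\circ\pi$ satisfies
$$|R_i(g)|\le C|g|^N,\qquad|YR_i(g)|\le C|g|^{N-1},\tag{5.2}$$
uniformly in $\ell$.

Let $Z_i$ be the sum of $X_i$ acting on $y$ and $Y_i$ acting on $g$, and let $\zeta=y-\pi(g)$. For $g\in B_\ell$, (5.2) gives $|Z\zeta|+|Z^2\zeta|\le C(|\zeta|+\mu)$. Thus $\Phi(y,g)=P(\zeta)$ satisfies
$$|Z\Phi|+|Z^2\Phi|\le C\sigma,$$
with $C$ independent of $\sigma$ and $\ell$.

Suppose that $\psi$ touches $u^\mu\circ\pi$ from above at $g\in B_\ell$, and let $y$ be a corresponding extremal point. Apply (2.1) to $u(y)-\psi(g)-\Phi(y,g)$, with equal vectors in the two factors. We obtain a limiting superjet of $u$ at $y$ with
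$$|p-Y\psi(g)|\le C\sigma,\qquad M\le Y^2\psi(g)+C\sigma I.$$
We fix $\sigma$ so small that $F(y,Y\psi(g),Y^2\psi(g))\ge\eta$, and so that the symmetric statement holds for $v$.

Now rescale. Put $U=u^\mu\circ\pi\circ\delta_\ell$, $V=v_\mu\circ\pi\circ\delta_\ell$ and
$$\tilde F(g,p,M)=\ell^2F(\pi(\delta_\ell g),p/\ell,M/\ell^2),\qquad g\in B_2.$$
After adding a bounded constant to $V$, we have $U\le V$ and $U(0)=V(0)$. By (1.3), for some $K_0$ independent of $\ell$,
$$\tilde F[U]+K_0\rho J[U]\ge\eta\ell^2,\qquad\tilde F[V]-K_0\rho J[V]\le0\qquad\text{in }B_1.\tag{5.3}$$

The operator $\tilde F$ has gradient constant $K\ell\le1$ and satisfies (4.2). In case (E) this is clear. In case (I), join $\delta_\ell g$ to $\delta_\ell g'$ by a geodesic, and use its controls for the fields $X_i$, starting at $\pi(\delta_\ell g)$. The resulting curve has length at most $\ell\,d(g,g')$. By (5.2) and Gronwall's lemma, it ends within Euclidean distance $C\ell^N$ of $\pi(\delta_\ell g')$. So (I) bounds the variation of $\tilde F$ by $C(d(g,g')^\gamma+\ell^{N\kappa})J$, and $\ell^{N\kappa}\le\rho$.

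*Third step: replacement by $\rho$-solutions.* Let $F^0$ be the Euclidean mollification of $\tilde F$ in $g$ at scale $\mu$. Enlarging $K_0$, we have $|F^0-\tilde F|\le K_0\rho J$. For small $\ell$, Lemma 2.2 applies to the operators $F^\pm=F^0\pm2K_0\rho J$. Solve
$$F^+[u_1]=0=F^-[v_1]\ \text{ in }D,\qquad u_1=U,\quad v_1=V\ \text{ on }\partial D.$$
Both functions are $\rho$-solutions for $\tilde F$ in $D$, with constants independent of $\ell$.

Fix $\chi_0\in C_c^\infty(D)$ with $\chi_0(0)=1$. By (5.3), $F^+[U+c\eta\ell^2\chi_0]\ge0$ and $F^-[V]\le0$. Comparison gives
$$u_1(0)-v_1(0)\ge c\eta\ell^2.$$

On the other hand, Lemma 2.2 gives $u_1-v_1\le C\mu^{-1}\phi^{1/2}$. This is at most $\rho^\theta$ where $\phi\le\mu^4$. By (2.3) and Proposition 4.1, no function $(u_1-v_1)\circ T_x-\rho^\theta b_x$ attains its maximum at $0$. Lemma 2.3 therefore yields
$$c\eta\ell^2\le C\rho^\theta\log(1/\mu)\le C\ell^{(N-1)\kappa\theta}\log(1/\ell).$$
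As $\ell\to0$, this contradicts (5.1). ∎

### 5.2 Hörmander systems and the Heisenberg group

**Corollary 5.1.** *Let $X$ satisfy Hörmander's condition in a connected open set $\Omega$. Let $F$ satisfy (1.2), and (1.3) either with $\omega=d_X^\gamma$, $\gamma>2/3$, or with (E). Suppose that $F[u]\ge0\ge F[v]$.*

*(i) If $u-v$ attains its supremum in $\Omega$, then it is constant.*

*(ii) If $\Omega$ is bounded, $u$ and $v$ are semicontinuous on $\overline\Omega$, and $u\le v$ on $\partial\Omega$, then $u\le v$ in $\Omega$.*

*Proof.* Theorem 5.1 gives (1.4). Under Hörmander's condition, a subsolution of $\mathcal M^+(X^2w)+K|Xw|=0$ that attains its maximum in $\Omega$ is constant [BG]. This proves (i), and (ii) follows. ∎

We finally return to the problem of [CT]. The next theorem covers the domains of their Theorems 4.1 and 4.5. It allows intrinsically Hölder coefficients, and it does not require the first order term to degenerate at characteristic points.

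**Theorem 5.2.** *Let $\Omega$ be a bounded domain in a Heisenberg group. Assume that each boundary point either has an exterior Korányi ball whose closure meets $\overline\Omega$ only at that point, or is a non-characteristic point near which $\partial\Omega$ is $C^2$. Let $F$ be as in Corollary 5.1, with $F(\cdot,0,0)$ bounded. Then, for every $\psi\in C(\partial\Omega)$, there is exactly one $u\in C(\overline\Omega)$ with $F[u]=0$ in $\Omega$ and $u=\psi$ on $\partial\Omega$.*

*Proof.* For suitable constants, $w_1=A_1-A_2e^{A_3z_1}$ is a supersolution larger than $\max|\psi|$. Put $S=\max_{\overline\Omega}w_1$.

Near each $x_0\in\partial\Omega$ there is a $C^2$ function $h$ with $h(x_0)=0$, $h>0$ elsewhere on $\overline\Omega$, and $\mathcal M^+(X^2h)\le0$. For an exterior ball of centre $y$ and radius $r$, take
$$h=r^{-s}-\varrho(y^{-1}x)^{-s},\qquad s=\tfrac\Lambda\lambda(Q-1)-1,$$
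where $\varrho$ is the Korányi gauge [CT, Lemma 3.3 and Remark 3.1]. At a non-characteristic point of $\Omega=\{\Phi>0\}$, take $h=1-e^{-C(\Phi+|x-x_0|^2)}$.

Given $\epsilon>0$, consider on $\overline\Omega\cap\{|x-x_0|\le\tau\}$ the function
$$W=\psi(x_0)+\epsilon+4S(1-e^{-Ah})+B\big(\tau^2-|z(x)-z(x_0)|^2\big).$$
For every $A>0$,
$$F[W]\le\sup|F(\cdot,0,0)|+SK^2/\lambda-2m\lambda B+2KB\tau.$$
Fix $B$ large and then $\tau$ small. Then $F[W]\le0$, $W\ge\psi$ on the portion of $\partial\Omega$ considered, and $W(x_0)\le\psi(x_0)+2\epsilon$. For large $A$ we also have $W>w_1$ where $|x-x_0|=\tau$. Thus $\min(W,w_1)$, extended by $w_1$, is a global supersolution lying above the boundary datum.

Lower barriers are built symmetrically. Since $\epsilon$ is arbitrary, the Perron solution attains $\psi$ continuously. Corollary 5.1 shows that it is continuous and unique. ∎
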